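\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\le{\leqslant}\def\ge{\geqslant}\def\vp{\varphi}\def\ve{\varepsilon}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\QQ{\mathbb Q}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cO{\mathcal O}\def\cX{\mathcal X}
\def\fc{\mathfrak c}\def\fd{\mathfrak d}\def\fe{\mathfrak e}\def\fm{\mathfrak m}
\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fS{\mathfrak S}
\def\va{\mathbf a}\def\vb{\mathbf b}\def\vc{\mathbf c}\def\one{\mathbf 1}
\def\lc{\preccurlyeq}
\newcommand{\head}[1]{\par\medskip{\bf #1:}\ }
\numberwithin{equation}{section}

\begin{document}
\title{\bf The least prime represented \\ by a binary cubic form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We prove the analogue of Linnik's theorem for binary cubic forms: an irreducible form of discriminant $\Delta$ with no fixed prime divisor represents a prime $p\le|\Delta|^L$, where $L$ is absolute. This comes from an asymptotic formula for prime values in which the coefficients of the form, the modulus of a congruence condition and the inverse relative size of the box may all be as large as a small power of the variables. In particular, the theorems of Linnik and Hoheisel hold for the primes $x^3+2y^3$.

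\section{\bf Introduction: Linnik's problem in degree three}

By a theorem of Linnik [L], every reduced residue class modulo $q$ contains a prime bounded by a fixed power of $q$. The same question can be put to any polynomial which takes prime values (see [AO] for a use of such bounds and [SS] for results on average). For an integral binary form $f$ of discriminant $\Delta$ it asks whether the least prime represented by $f$ satisfies
\begin{equation}\label{least}
p_{\min}(f)\le|\Delta|^L
\end{equation}
with an absolute constant $L$. For definite quadratic forms this is a question about the least prime ideal in a class. It was answered in the works of Fogels [Fo] and Weiss [W], and Thorner and Zaman [TZ] obtained $p_{\min}(f)\ll|\Delta|^{694}$.

Call a binary cubic form {\sl admissible} if it has integer coefficients, is irreducible over $\QQ$, and no prime divides all of its values. Such a form takes only about $N^{2/3}$ values up to $N$, and it is already difficult to show that any of these is prime. Infinitely many prime values have been found in the following cases:
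\[
\begin{array}{ll}
x^3+2y^3 & \text{(Heath-Brown [HB], 2001)}\\
\text{a fixed admissible form} & \text{(Heath-Brown, Moroz [HM1], 2002)}\\
\text{the same, in a fixed residue class} & \text{(Heath-Brown, Moroz [HM2], 2004)}\\
x^3+2y^3 \text{ with } y \text{ small} & \text{(Li [Li], 2021).}
\end{array}
\]
Maynard [Ma] treated incomplete norm forms of higher degree. In all these works the number field is fixed, and the method of [HB] rests on a theorem of Siegel--Walfisz type, which reaches only conductors of logarithmic size. As far as we know, no bound like~\eqref{least} has been obtained for cubic forms.

In this paper we prove~\eqref{least} for every admissible cubic form (Theorem 7.3). We deduce it from the expected asymptotic formula for the number of prime values of $f(x,y)$ with $|x|,|y|\le X$, which we establish in the range
\begin{equation}
X\ge Q^L .
\end{equation}
Here $Q$ bounds the coefficients of $f$, and the point $(x,y)$ may be confined to residue classes to a modulus $q\le Q$ and to a square of side $X/Q$ (Theorem 7.2). The result is new even for a single form. For example, if $q\ge2$, $(a,q)=1$ and the congruence is soluble, then there is a prime
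\begin{equation}
p=x^3+2y^3\equiv a \pmod q,\qquad p\le q^L,
\end{equation}
and every interval $[N,N+N^{1-1/L}]$ with $N$ large contains a prime $x^3+2y^3$ (Theorem 7.4). We have not computed $L$.

Zero-free half-planes have recently been obtained for Dirichlet characters and for Hecke characters of finite order [O1], [Liu], [CW]. A cubic field has infinitely many units, so our problem involves characters of infinite order, and we do not use these results. We do use the non-existence of Landau--Siegel zeros [O2], [K], but only for congruence conditions which are not invariant under scaling of $(x,y)$. The proof of~\eqref{least} is independent of it.

Passing from ideals to lattice points costs a power of $Q$, so the bilinear sums must be treated with a power saving. We get this saving by comparing the values of $f$ with a model which retains all the major arcs (Sections 3 and 5). The model is then expanded into Hecke characters, and at this stage nothing may be lost, not even a logarithm (Sections 4 and 6).

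The closest earlier work in this respect is that of Merikoski [Me] on Gaussian primes in sparse sets, where the bilinear sums are likewise reduced to Hecke characters of polynomially large conductor. Lemma 3.1 and the use of the cross product in Lemma 3.2 are due to Heath-Brown [HB], and the decomposition in Section 2 follows Harman [Ha]. Lemma 4.1 is a version of Gallagher's prime number theorem [Ga]. To prove it we use the technique of Friedlander and Iwaniec [FI2], in which one factor is bounded by the classical zero-free region and two others in mean square by a sieve, so that no zero density theorem is needed; see also [GHS], [MMT]. The standard results that we quote are collected in the Appendix.

\section{\bf The sieve decomposition}

Throughout, $\tau>0$ is sufficiently small and $X$ is large in terms of $\tau$. We put
\begin{equation}
z=X^{\tau},\qquad Q=X^{\tau^9},\qquad R=Q^{C_1},\qquad T=R^{C_2},
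\end{equation}
where $C_1,C_2$ are large absolute constants. Thus $z$ exceeds any fixed power of $T$, while $\log X$ and the divisor functions that occur are less than $Q$. Implied constants are absolute unless indicated. We write $F\lc G$ for $F\ll Q^{O(1)}G$. Here, and wherever $Q^{O(1)}$ appears, the exponent does not depend on $C_1,C_2$.

An integer is {\sl $u$-rough} if it has no prime factor less than $u$, and $p(d)$ is the least prime factor of $d$. Let $\cA=(a_n)$ and $\cB=(b_n)$ be non-negative sequences supported on $X^3/R<n<X^3R$. Let $\cC=(c_n)$ be their difference and put
\[
S(\cC_d,u)=\sum_{m\ u\text{-rough}}c_{dm}.
\]
For squarefree $d$ we write
\[
\sum_{d|n}a_n=g(d)X_\cA+r_d,\qquad \sum_{d|n}b_n=g'(d)X_\cB+r'_d
\]
with $g,g'$ multiplicative. Let $V(u)$, $V'(u)$ be the products of $1-g(p)$, $1-g'(p)$ over $p<u$. We assume that, for some $\Xi>0$,
\begin{gather}
0\le g(p),g'(p)\le\min(3/p,7/8),\qquad g(p)-g'(p)\ll p^{-2}\ \text{ if } p\ge z,\label{H1}\\
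\sum_{d\le X^{7/4}}\bigl(|r_d|+|r'_d|\bigr)\ll\Xi/Q,\label{H2}\\
X_\cA V(u)=\bigl(1+O(1/Q)\bigr)X_\cB V'(u)\ll\Xi/\log u\quad\text{if } u\ge z.\label{H3}
\end{gather}
Put $U_1=XR^{21}$ and $U_2=X^{3/2}R^{-21}$. Our last assumption is that
\begin{equation}\label{H4}
\sum_d\lambda_dS(\cC_d,p(d))\ll\tau\,\Xi/\log X
\end{equation}
for all $|\lambda_d|\le1$ supported on the squarefree $z$-rough integers in one of the ranges
\begin{equation}\label{ranges}
U_1\le d\le U_2,\qquad X^{3/2}R^{22}\le d\le X^2R^{-22}.
\end{equation}
In the second range it is the complementary divisor $n/d$ which lies between $U_1$ and $U_2$.

\head{Proposition 2.1}{\sl Under the assumptions~\eqref{H1}--\eqref{H4} we have}
\[
\sum_pa_p=\sum_pb_p+O(\tau\,\Xi/\log X).
\]

\head{Proof} Put $z_1=U_2/U_1=X^{1/2}R^{-42}$, $z_2=XR^{-21}$, $z_3=(X^3R)^{1/2}$. By Buchstab's identity, $\sum_pc_p=S(\cC,z_3)$ equals
\[
S(\cC,z_1)-\sum_{z_1\le p<z_2}S(\cC_p,z_1)+\sum_{z_1\le p'<p<z_2}S(\cC_{pp'},p')-\sum_{z_2\le p<z_3}S(\cC_p,p).
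\]
The last two sums are covered by~\eqref{H4}, except for the moduli $d=pp'$ or $d=p$ with $XR^{-84}\le d<U_1$ or $U_2<d<X^{3/2}R^{22}$. For these we sift $\cA_d$ and $\cB_d$ only up to $X^{1/200}$, with level $X^{1/5}$. By Lemma A1 each gives $O(\Xi/d\log X)$, plus remainders which are covered by~\eqref{H2}. The sum of $1/d$ over these moduli is $O(\log R/\log X)=O(\tau)$.

In the first two terms we use $S(\cC_d,u)=S(\cC_d,z)-\sum_{z\le p<u}S(\cC_{dp},p)$, and we repeat this for as long as the modulus is less than $U_1$. Every new prime is less than $z_1$. We are therefore left with terms $\pm S(\cC_d,p(d))$ with $U_1\le d\le U_2$, which are covered by~\eqref{H4}, and terms $\pm S(\cC_d,z)$ with $d<U_1$. The moduli are distinct, squarefree and $z$-rough. Over such $d$ the sums of $g(d)$ and $g'(d)$ are $O(\tau^{-3})$, and the sum of $|g(d)-g'(d)|$ is $O(\tau^{-3}/z)$. Hence Lemma A1 with level $X^{1/2}$ gives
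\[
\sum_{d<U_1}|S(\cC_d,z)|\ll\tau^{-4}e^{-1/2\tau}\,\Xi/\log X+\tau^{-3}\,\Xi/Q,
\]
which completes the proof.

\medskip
2.1\, {\bf The sequence of values:}
\smallskip

Let $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$ be admissible and write $v=(x,y)$. Let $\Omega$ be a non-empty set of classes $v \pmod q$ with $(f(v),q)=1$. We call $\Omega$ {\sl homogeneous} if it is stable under multiplication by the integers prime to $q$. With $\rho(p)$ the number of zeros of $f$ in $(\ZZ/p\ZZ)^2$, the singular series is
\begin{equation}\label{sing}
\fS=\frac{|\Omega|}{q\vp(q)}\prod_{p\nmid q}\Bigl(1-\frac{\rho(p)}{p^2}\Bigr)\Bigl(1-\frac1p\Bigr)^{-1}.
\end{equation}
Until Theorem 7.2 we assume that
\begin{equation}\label{data}
|f_i|\le Q,\qquad q\le Q,\qquad 2f_0^2\Delta\mid q .
\end{equation}
We also take a smooth function $0\le w\le1$ on $\RR^2$, supported where $|v|\le2X$ and $|f(v)|\ge X^3/Q$, such that
\begin{equation}\label{weight}
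\partial^jw\ll_j(Q/X)^j,\qquad \textstyle\int w\ge X^2/Q.
\end{equation}
Here $\partial^j$ is any partial derivative of order $j$. We choose
\[
a_n=\sum_{v\in\Omega,\ |f(v)|=n}w(v),\qquad \Xi=\fS\int w,
\]
where $v\in\Omega$ means that $v\in\ZZ^2$ has its class in $\Omega$. The sequence $\cB$ will be defined in Section 6.

Let $K$ be the cubic field generated by a root of $f$, $\cO$ its ring of integers and $\kappa$ the residue of $\zeta_K$ at $1$. Put
\[
E_p=\prod_{\fp|p}(1-N\fp^{-1}),\qquad 1+\sigma_p=\bigl(1-\rho(p)p^{-2}\bigr)/E_p\quad(p\nmid q).
\]
If $p\nmid q$ and $f(t,1)$ has $\nu(p)$ roots modulo $p$, then $\rho(p)=1+(p-1)\nu(p)$ and $E_p=1-\nu(p)/p+O(p^{-2})$. Hence $\sigma_p\ll p^{-2}$ and, $q$ being even, $\prod(1+\sigma_p)\asymp1$. Since $\kappa=\prod_p(1-1/p)/E_p$, we have
\begin{equation}\label{kS}
\kappa\fS=|\Omega|q^{-2}\prod_{p|q}E_p^{-1}\prod_{p\nmid q}(1+\sigma_p).
\end{equation}
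In particular $X^2\lc\Xi$, by Lemma A4.

\section{\bf Bilinear forms: orthogonal vectors versus major arcs}

This section does not involve the form $f$. Let $R$ be large and
\begin{equation}\label{AB}
R^{10}B\le A\le B^2R^{-10},\qquad ABR^{-2}\le H\le ABR^{-1}.
\end{equation}
Note that $B\ge R^{20}$. We compare the indicator function $\delta(n)$ of $n=0$ with
\[
\delta_R(n)=H^{-1}e^{-\pi n^2/H^2}\sum_{r\le R}c_r(n),
\]
where $c_r(n)$ is the Ramanujan sum. Fix a smooth radial function $0\le\psi\le1$ on $\RR^3$, equal to $1$ for $\frac12\le|u|\le1$ and supported on $\frac14\le|u|\le2$. By Lemma A2, for a primitive $\vb\in\ZZ^3$ with $|\vb|\le2B$,
\begin{equation}\label{perp}
\#\{\va\in\ZZ^3;\ |\va|\le2A,\ \va\cdot\vb=0\}\ll A^2/|\vb|.
\end{equation}

Let $R^{-1}\le\ve\le1$. We call a sequence $(\beta_\vb)$ {\sl $\ve$-uniform} if it is supported on primitive vectors with $B/4\le|\vb|\le2B$ and
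\[
\sum_\vb|\beta_\vb|^2\ll B^3,\qquad \hat\beta(\xi)=\sum_\vb\beta_\vb e(-\xi\cdot\vb)\ll\ve B^3\quad\text{for all }\xi\in\RR^3.
\]
For primitive vectors we write $\vb\sim_n\vb'$ if $n$ divides $\vb\times\vb'$. This means that $\vb'\equiv l\vb\pmod n$ for some $l$ prime to $n$, so it is an equivalence relation.

\head{Lemma 3.1}{\sl If $\beta$ is $\ve$-uniform and $N\le B$, then}
\[
\sum_{n\le N}n\sum_{\vb\sim_n\vb'}\beta_\vb\bar\beta_{\vb'}\ll(\ve^{1/2}+N/B)B^6\log B.
\]

\head{Proof} An equivalence class consists of $\vp(n)$ residue classes. By Cauchy's inequality and orthogonality the inner sum is at most $n^{-2}\sum_{\vc\bmod n}|\hat\beta(\vc/n)|^2$. Reducing the fractions, we get the bound
\[
(\log B)\sum_{r\le N}r^{-1}\sum_{\vc\bmod r,\ (\vc,r)=1}|\hat\beta(\vc/r)|^2.
\]
The terms with $r\le\ve^{-1/2}$ contribute $O(\ve^{1/2}B^6)$ to the double sum.

Consider the reduced fractions with $D<r\le2D$, where $D\le B$, and fix one of them, $\vc_0/r_0$. If $\vc/r$ is within $O(1/B)$ of it, then $r_0\vc-r\vc_0$ is a point of the lattice $\ZZ\vc_0+r_0\ZZ^3$ of length $O(D^2/B)$. This point determines $r$ modulo $r_0$, hence $r$ and $\vc$. The lattice has determinant $r_0^2$ and its successive minima lie in $[1,r_0]$. As $D^2/B\le r_0$, Lemma A2 shows that there are $O(1+D^2/B)$ such points. By Lemma A3 the range $D<r\le2D$ contributes $O\bigl((D^{-1}+D/B)B^6\bigr)$. We sum this over dyadic $D\ge\ve^{-1/2}$.

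\head{Lemma 3.2}{\sl If $\beta$ is $\ve$-uniform and $k$ is either $\delta$ or $\delta_R$, then}
\begin{equation}\label{L2}
\sum_{\substack{A/2<|\va|\le A\\ \va\ \rm primitive}}\Bigl|\sum_\vb\beta_\vb k(\va\cdot\vb)\Bigr|^2\ll\ve^{1/32}AB^4\log B.
\end{equation}

\head{Proof} We first show that in both cases the left side is at most
\begin{equation}\label{kernel}
\frac A{B^2}\sum_{n\le N}n\sum_{\vb\sim_n\vb'}\beta_\vb\bar\beta_{\vb'}F_n\Bigl(\frac\vb B,\frac{\vb'}B\Bigr)+O(AB^4R^{-10})
\end{equation}
with $N=16BR^{-10}$ and suitable functions $F_n$.

Let $k=\delta$. For $\va\ne0$ let $G(\va)$ be the sum of $\beta_\vb\bar\beta_{\vb'}$ over the pairs orthogonal to $\va$ with $\vb\times\vb'\in\ZZ\va$. If $\va$ is $m$ times a primitive vector, the last condition says that $\vb\sim_m\vb'$. Therefore $G(\va)\ge0$, and for $m=1$ it is the square in~\eqref{L2}. So our sum is at most $\sum_\va\psi(\va/A)G(\va)$. The pairs $\vb'=\pm\vb$ give $O(A^2B^2)$ by~\eqref{perp}. For the other pairs $\vb\times\vb'=\pm n\va$ with $1\le n\le16B^2/A$. This gives~\eqref{kernel} with
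\[
F_n(u,u')=2\lambda\,\psi(\lambda\,u\times u'),\qquad\lambda=B^2/nA.
\]

Let $k=\delta_R$. We insert the majorant $e^{\pi-\pi|\va|^2/A^2}$, sum over all $\va\in\ZZ^3$, open the square and the Ramanujan sums, and apply Poisson's formula. The frequencies are $h\vb/r-h'\vb'/r'$ modulo $\ZZ^3$. A non-zero frequency has length at least $R^{-2}$, and the Gaussian in $\va$ has width $\gg H/B\ge AR^{-2}$ in every direction. These frequencies therefore contribute an amount exponentially small in $A$. As $\vb,\vb'$ are primitive, the zero frequency occurs only if $r=r'$ and $\vb\sim_r\vb'$, and then for $\vp(r)$ pairs $h,h'$. Evaluating the Gaussian integral, we get~\eqref{kernel} with $F_n=0$ for $n>R$ and otherwise
\[
F_n(u,u')=e^\pi\frac{\vp(n)}n\bigl(|u\times u'|^2+\eta^2(|u|^2+|u'|^2)+\eta^4\bigr)^{-1/2},\qquad\eta=\frac H{AB}.
\]

Put $Y=\ve^{-1/32}\le R$. We split $F_n$ smoothly into a part supported on $|u\times u'|\ge1/Y$ and a part supported on $|u\times u'|\le2/Y$, both cut off smoothly to $|u|,|u'|\le3$.

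In both cases the derivatives of order $j$ of the first part are $O_j(Y^{1+2j})$. Its Fourier transform on $\RR^6$ is therefore $O(Y^{15}(1+|\xi|)^{-7})$, uniformly in $n$. Fourier inversion replaces the two copies of $\beta$ by twists with additive characters, which are again $\ve$-uniform. By Cauchy's inequality and Lemma 3.1 this part contributes $O(Y^{15}\ve^{1/2}AB^4\log B)$ to~\eqref{kernel}.

For the second part we use $2|\beta_\vb\beta_{\vb'}|\le|\beta_\vb|^2+|\beta_{\vb'}|^2$. It suffices to show, for fixed $\vb$, that the sum of $AB^{-2}nF_n$ over $n$ and $\vb'$ is $O(ABY^{-1}\log B)$. If $k=\delta$, only $n\ll B^2/AY$ occur. For each of them there are $O(A^2/B)$ vectors $\va=\vb\times\vb'/n$ by~\eqref{perp}. Each $\va$ determines $\vb'$ modulo $\ZZ\vb$, hence in $O(1)$ ways, and the bound follows. If $k=\delta_R$, then $\vb'$ lies within $O(B/Y)$ of the line $\RR\vb$. For $\eta B\le t\ll B/Y$ we have $t\ge R\ge n$, so there are $O(Bt^2n^{-2})$ vectors $\vb'\sim_n\vb$ within $t$ of this line. We have $F_n\ll B/t$ at distance $\asymp t$, and $F_n\ll1/\eta$ everywhere. Summing $At/n$ over dyadic $t$ and $n\le R$ gives the bound again.

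\head{Lemma 3.3}{\sl For every $\xi\in\RR^3$ we have}
\[
\sum_{|\va|\le A}\Bigl|\sum_{\vb\ \rm primitive}\psi(\vb/B)e(\xi\cdot\vb)(\delta-\delta_R)(\va\cdot\vb)\Bigr|\ll(AB)^2R^{-1/2}.
\]

\head{Proof} We detect primitivity by $\sum_{d|\vb}\mu(d)$. If $\vb$ has content $l$, then $\sum_\va\delta(\va\cdot\vb)\ll lA^2/B$ by~\eqref{perp}. Moreover $\sum_\va|\delta_R(\va\cdot\vb)|\ll R^2A^2/B$, since $H\ge B$. There are $O(B^3/l^3)$ such $\vb$, so the terms with $d>R^2$ contribute $O((AB)^2/R)$.

Let $d\le R^2$ and $B'=B/d$. We have
\[
(\delta-\delta_R)(n)=\int_0^1(1-m(t))e(nt)\,dt,\qquad m(t)=\sum_{h/r}e^{-\pi H^2(t-h/r)^2},
\]
the sum being over all reduced fractions with $r\le R$. Here $1-m(t)\ll1$ for all $t$, and $1-m(t)\ll1/R$ if $t$ is within $R^{1/2}/AB$ of such a fraction. By Poisson's formula the sum over the multiples $\vb$ of $d$ is $\ll B'^3\prod_{i\le3}(1+B'\|d\xi_i+dta_i\|)^{-2}$. Summing over $\va$, we see that $d$ contributes
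\[
\ll B'^3\int_0^1|1-m(t)|\,\mathcal N(t)^3\,dt,
\]
where $\mathcal N(t)$ counts the $|n|\le2A$ with $\|ndt\|\le1/B'$.

Let $\lambda(t)\ge1/A$ be the first minimum of the lattice of points $(n/A,\,B'(ndt-h))$ with $n,h\in\ZZ$. Then $\mathcal N(t)\ll A/B'+1/\lambda(t)$ by Lemma A2. For $s<1$ the set where $\lambda(t)\le s$ has measure $O(s^2A/B')$. Hence the integral of $\lambda(t)^{-3}$ over $\lambda(t)\ge s$ is $O(1+A/B's)$. Taking $s=1/A$, we find that $d$ contributes $O(A^3+(AB/d)^2)$.

If $d\le R^{1/2}$, we split the integral at $s=R^{1/2}/A$. When $\lambda(t)<s$, the point $t$ is within $R^{1/2}/AB$ of a fraction $h/nd$ with $nd\le R$, so $1-m(t)\ll1/R$. The bound then improves to $O(A^3+(AB/d)^2R^{-1/2})$. Summing over $d$ and using $A\le B^2R^{-10}$ proves the lemma.

\smallskip
We combine the last two lemmas by separating the large Fourier coefficients, as in the transference argument of Green [G].

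\head{Proposition 3.4}{\sl Assume~\eqref{AB}. Let $|\alpha_\va|,|\beta_\vb|\le1$ be supported on primitive vectors with $A/2<|\va|\le A$ and $B/2<|\vb|\le B$. Then}
\[
\sum_\va\sum_\vb\alpha_\va\beta_\vb(\delta-\delta_R)(\va\cdot\vb)\ll(AB)^2R^{-1/800}\log B.
\]

\head{Proof} Write $\beta=\beta'+\beta''$ on $\ZZ^3$, where $\beta'$ is the part of the integral $\int\hat\beta(\xi)e(\xi\cdot\vb)d\xi$ over the torus on which $|\hat\beta|>B^3R^{-1/4}$. Multiply this identity by $\psi(\vb/B)$ and restrict it to primitive vectors, which leaves $\beta$ unchanged. By Parseval's formula the integral of $|\hat\beta|$ over the set just described is $O(R^{1/4})$. So $\beta'$ contributes $O((AB)^2R^{-1/4})$ by Lemma 3.3.

We claim that the piece coming from $\beta''$ is $R^{-1/12}$-uniform. Indeed $\sum|\beta''_\vb|^2\ll B^3$, and
\[
\sum_{d|\vb}\psi(\vb/B)\beta''_\vb e(-\xi\cdot\vb)\ll B^3\min(R^{-1/4},d^{-3/2}).
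\]
The first bound holds because the Fourier transform of $\psi(\vb/B)\one_{d|\vb}$ has bounded $L^1$-norm, and the second holds by Cauchy's inequality. Summing over $d$ proves the claim. By Cauchy's inequality and Lemma 3.2 this piece contributes $O((AB)^2R^{-1/768}\log B)$.

\section{\bf Prime ideals with a character}

By a {\sl Hecke character} we mean a character of the id\`ele class group of $K$ which is trivial on the diagonally embedded positive reals. We write $\chi(\fn)$ for the associated primitive character on ideals. At an infinite place $\chi$ has the form $(x/|x|)^{k}|x|^{it}$. Let $\|\chi\|$ be the maximum of these numbers $|k|,|t|$, of the norm of the conductor, and of $|d_K|$. In this section $\fp$ denotes a prime ideal of degree one, except in Euler products.

\head{Lemma 4.1}{\sl Let $z\le P\le X^4$, and let $\cX$ be a set of Hecke characters with $\|\chi\|\le T$. For $\chi\in\cX$ let $g_\chi$ be a smooth function supported on $[P,PT]$ with}
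\[
\int|g_\chi(u)|\,du\ll1,\qquad u^{j+1}g_\chi^{(j)}(u)\ll_jT^{1+j/2}.
\]
{\sl Then}
\[
\sum_{\chi\in\cX}\Bigl|\sum_\fp\chi(\fp)g_\chi(N\fp)\log N\fp-\one_{\chi=1}\int g_\chi(u)\,du\Bigr|\ll\frac{\log T}{\log P}.
\]

\head{Proof} By Lemma A4 there are $T^{O(1)}$ characters, so we may include all the other prime powers at a cost of $T^{O(1)}P^{-1/2}$. Put $\sigma=1+1/\log P$. The expression inside the absolute value becomes
\begin{equation}\label{mellin}
\frac1{2\pi i}\int_{(\sigma)}G(s,\chi)\tilde g_\chi(s)\,ds,\qquad G(s,\chi)=-\frac{L'}L(s,\chi)-\frac{\one_{\chi=1}}{s-1}.
\end{equation}
The Mellin transform satisfies $\tilde g_\chi(s)\ll1$ for $|\mathrm{Re}\,s-1|\le1/\log P$, and
\begin{equation}\label{decay}
\tilde g_\chi(s)\ll_jT^2P^{\mathrm{Re}\,s-1}(\sqrt T/|s|)^j\qquad(\tfrac12\le\mathrm{Re}\,s\le\sigma).
\end{equation}

We mollify by a product of two sieve weights, as in [Gr], taking them smooth as in [GT]. Fix a smooth compactly supported $0\le k\le1$ on $\RR$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
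\[
\theta_Z(\fn)=\sum_{\fe|\fn}\mu(\fe)k\Bigl(\frac{\log N\fe}{\log Z}\Bigr),\qquad Z=P^{1/100},\quad Y=Z^{1/100},\quad\theta=\theta_Y\theta_Z.
\]
Writing $k(u)=\int\hat k(t)e^{-itu}dt$, we have
\[
\theta_Z(\fn)^2\ll\int|\hat k(t)|\prod_{\fp|\fn}\bigl|1-N\fp^{-it/\log Z}\bigr|^2dt.
\]
There are at most three prime ideals above each $p$, and
\[
\sum_p\min(1,|t|\log p/\log Z)^2p^{-\sigma}\ll\log(2+|t|).
\]
The same holds for $Y$. Taking Euler products, we obtain
\begin{equation}\label{theta}
\sum_\fn\bigl(\theta_Y(\fn)^2+\theta_Z(\fn)^2\bigr)N\fn^{-\sigma}\ll1.
\end{equation}
Let $F(s,\chi)=\sum\theta(\fn)\chi(\fn)N\fn^{-s}$. Then $F=LM$, where $M(s,\chi)$ is a sum of $O(Z^3)$ terms $cN\fe^{-s}$ with $|c|\le1$. The series $F-1$ is supported on $N\fn>Z$. We claim that
\begin{equation}\label{meansq}
\sum_{\chi\in\cX}\int_{-T}^T|F(\sigma+it,\chi)-1|^2dt\ll1/\log P.
\end{equation}

For $y\ge Z/2$ and $\chi\ne\chi'$, Lemma A4 gives
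\[
\sum_{N\fn\le y}\theta_Y(\fn)^2=my+O(yZ^{-1/6}),\qquad\sum_{N\fn\le y}\theta_Y(\fn)^2\chi(\fn)\bar\chi'(\fn)\ll yZ^{-1/6},
\]
since the errors are $O(T^{O(1)}Y^5y^{3/4})$. Comparison with~\eqref{theta} on $P<N\fn\le P^2$ shows that $m\ll1/\log P$. Now restrict the vectors $\theta_Y\chi$ to the set $I$ of ideals with $y<N\fn\le ye^{1/T}$. Every row of their Gram matrix has absolute sum $O(y/T\log P)$. Therefore
\[
\sum_\chi\Bigl|\sum_{\fn\in I}\theta(\fn)\chi(\fn)N\fn^{-\sigma}\Bigr|^2\ll\frac1{T\log P}\sum_{\fn\in I}\theta_Z(\fn)^2N\fn^{1-2\sigma}.
\]
Gallagher's inequality (Lemma A3) and~\eqref{theta} now give~\eqref{meansq}.

In~\eqref{mellin} we write
\[
G=G\,(F-1)^2+GF(2-F).
\]
For $|t|\le T$ we have $G\ll\log T$ by Lemma A5, so by~\eqref{meansq} the first term contributes $O(\log T/\log P)$ in total. For $|t|>T$ we use $G\ll\log P$, $F\ll1$ and~\eqref{decay}.

The second term has no poles at the zeros of $L(s,\chi)$. We move it to the line $\mathrm{Re}\,s=\frac12$, where it is $O(Z^6(T|s|)^{O(1)})$, and get a total of $O(T^{O(1)}Z^6P^{-1/2})$. For $\chi=1$ there is also a residue at $s=1$. In that case
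\[
\sum_{N\fn\le y}\theta(\fn)=m'y+O(T^{O(1)}Z^3y^{3/4}),
\]
and $m'\ll1/\log P$ by~\eqref{theta} as before. On the circle $|s-1|=1/\log P$, partial summation gives
\[
F(s,1)=\sum_{N\fn\le P}\theta(\fn)N\fn^{-s}+m'\frac{P^{1-s}}{s-1}+O(1)\ll1.
\]
Since $G\ll\log T$ on this circle, the residue is $O(\log T/\log P)$.

\section{\bf A model for the values of the form}

Let $\vartheta\in\cO$ be a root of $t^3+f_1t^2+f_0f_2t+f_0^2f_3$, which has discriminant $f_0^2\Delta$. Put
\[
\gamma(v)=f_0x-\vartheta y,\qquad\fd=(f_0,\vartheta).
\]
Then $N\gamma(v)=f_0^2f(v)$, and $N\fd=f_0^2$ by Gauss's lemma. So $\gamma(v)\fd^{-1}$ is an integral ideal of norm $|f(v)|$.

Let $\ell:K\to\QQ$ be a linear form with $\ell(1)=\ell(\vartheta)=0$ and $\ell(\fd)=\ZZ$, and let $\fd_0$ be its kernel in $\fd$. The index of $\ZZ f_0+\ZZ\vartheta+\ZZ\vartheta^2$ in $\cO$ divides $f_0^2\Delta$. Hence $\ell(\vartheta^2)$ and the index $\iota=[\fd_0:\gamma(\ZZ^2)]$ both divide $q$. Let $\Gamma$ be the union of the classes $\gamma(v)+q^2\fd$ with $v\in\Omega$. Since $q^2\fd_0\subset\gamma(q\ZZ^2)$, we have
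\begin{equation}\label{Gamma}
\Gamma\cap\fd_0=\{\gamma(v);\ v\in\Omega\},
\end{equation}
and $\Gamma$ consists of $q^2|\Omega|/\iota$ classes.

On $K_\infty=K\otimes\RR$ we use the coordinates $\gamma=\gamma(x,y)+n\vartheta^2/\ell(\vartheta^2)$, so that $n=\ell(\gamma)$. The lattice $\fd$ has covolume $1$ for the measure $\iota\,dx\,dy\,dn$. The matrix taking $(x,y,n)$ to the three conjugates of $\gamma$, and its inverse, have entries $\lc1$. On the support of $w$ every conjugate of $\gamma(v)$ has size $XQ^{O(1)}$, because their product is at least $X^3/Q$ in absolute value.

Put $\tilde w(\gamma)=w(x,y)w_0(nQ^C/X)$, where $0\le w_0\le1$ is a fixed bump function equal to $1$ near $0$. We take the absolute constant $C$ so large that all conjugates still have size $XQ^{O(1)}$ on the support of $\tilde w$. With $H=XR^{-3/2}$ in the definition of $\delta_R$, we set
\[
a(\fn)=\sum_{\substack{\gamma\in\Gamma\\(\gamma)=\fn\fd}}\tilde w(\gamma)\delta(\ell(\gamma)),\qquad
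a^*(\fn)=\sum_{\substack{\gamma\in\Gamma\\(\gamma)=\fn\fd}}\tilde w(\gamma)\delta_R(\ell(\gamma)).
\]
Both are supported on ideals prime to $q$ of norm $X^3Q^{O(1)}$. By~\eqref{Gamma}, $a_n=\sum_{N\fn=n}a(\fn)$.

\head{Lemma 5.1}{\sl Let $|\alpha(\fm)|,|\beta(\fn)|\le1$ be supported on ideals of squarefree norm, with $U_1\le N\fn\le U_2$. Then}
\[
\sum_\fm\sum_\fn\alpha(\fm)\beta(\fn)\bigl(a(\fm\fn)-a^*(\fm\fn)\bigr)\lc X^2R^{-1/800}.
\]

\head{Proof} We may assume that $\fm\fn$ is prime to $q$. The fundamental units can be exponentially large in $Q$, so we do not fix representatives of the ideal classes. Instead, by Minkowski's theorem, we choose for each $\fm$ one element $0\ne\mu\in\fm$ whose conjugates are all at most $(|d_K|^{1/2}N\fm)^{1/3}$. Then $(\mu)=\fm\fc$ with $N\fc\le|d_K|^{1/2}$, and the conjugates of $\mu$ have the same size up to factors $Q^{O(1)}$. There are $\lc1$ ideals $\fc$, and we fix one of them.

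For given $\fm$, the pairs $\fn,\gamma$ with $(\gamma)=\fm\fn\fd$ correspond bijectively to the non-zero elements $\nu=\gamma/\mu$ of $\fd\fc^{-1}$, by $\fn\fd=\nu\fc$. Take a reduced basis $e_1,e_2,e_3$ of $\fc$, so that its conjugates are $\lc1$. Define $\va,\vb\in\ZZ^3$ by
\[
\mu=\sum a_ie_i,\qquad b_i=\ell(e_i\nu).
\]
Then $\ell(\mu\nu)=\va\cdot\vb$. The linear maps $\mu\mapsto\va$, $\nu\mapsto\vb$ and their inverses have norm $\lc1$.

The vector $\va$ is primitive, since $p|\va$ implies $p|\fm$. Suppose that $p|\vb$, that is, $\ell(\fn\fd)\subset p\ZZ$. If $p|q$, then $\fn\fd+p\fd=\fd$, which contradicts $\ell(\fd)=\ZZ$. If $p\nmid q$, then $\fd\otimes\ZZ_p=\cO\otimes\ZZ_p=\ZZ_p[\vartheta]$, and the pairing $\ell(\gamma\gamma')$ is unimodular on this ring. Hence $p|\fn$, which is impossible too. So $\vb$ is primitive.

We fix $\mu$ modulo $q^2\fc$ and $\nu$ modulo $q^2\fd\fc^{-1}$, which decides whether $\mu\nu\in\Gamma$. We also put $|\va|,|\vb|$ into dyadic ranges $(A/2,A]$, $(B/2,B]$. This makes $\lc1$ cases. In a non-empty case we have $AB=XQ^{O(1)}$ and $B^3=Q^{O(1)}N\fn$. Thus $R^{14}\lc A/B$ and $R^{21}\lc B^2/A$, so~\eqref{AB} holds if $C_1$ is large.

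Finally, as a function of $(\va/A,\vb/B)$, the weight $\tilde w(\mu\nu)\psi(\va/A)\psi(\vb/B)$ has derivatives $\lc1$ up to order $7$. Fourier inversion on $\RR^6$ separates the variables at a cost $\lc1$, and Proposition 3.4 gives the result.

\smallskip
The model $a^*$ changes sign, and the trivial bound for it loses a power of $R$. Nevertheless, each of its multiplicative Fourier coefficients is dominated by the principal one.

\head{Lemma 5.2}{\sl There is a set $\cX$ of Hecke characters with $\|\chi\|\le R^4$, containing $\chi=1$, such that for all $\fn$ of $z$-rough norm}
\begin{equation}\label{expand}
a^*(\fn)=\sum_{\chi\in\cX}\chi(\fn)W_\chi(N\fn)+O(X^{-1}R^{-3}).
\end{equation}
{\sl The functions $W_\chi$ are smooth and supported on $X^3/R<u<X^3R$. Moreover, $W=W_1$ is non-negative and}
\begin{equation}\label{W}
W_\chi\ll W,\qquad u^jW_\chi^{(j)}(u)\ll_j\frac{R^{2j+2}}X,\qquad\int W=\bigl(1+O(R^{-1/3})\bigr)\Xi.
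\end{equation}
{\sl If $\Omega$ is homogeneous, then $\cX$ contains no character $\chi_d\circ N$ with $\chi_d$ a quadratic Dirichlet character.}

\head{Proof} Let $\mathcal G$ be the set of finite id\`eles which generate $\fd$. It is a coset of $\hat\cO^\times$, and we give it total measure $1$. For an id\`ele $\xi=(\gamma,\xi_f)$ with $\xi_f\in\mathcal G$ put
\[
\Psi(\xi)=\Phi(\gamma)\one_\Gamma(\xi_f)\sum_{r\le R}c_r(\ell(\xi_f)),\qquad\Phi(\gamma)=\tilde w(\gamma)H^{-1}e^{-\pi\ell(\gamma)^2/H^2},
\]
and put $\Psi(\xi)=0$ if $\xi_f\notin\mathcal G$. The sum of $\Psi$ over translates by $K^\times$ is a smooth function on the id\`ele class group. At an id\`ele which generates $\fn^{-1}$ and equals $1$ away from $\fn$, its value is $a^*(\fn)$, because $\fn$ is prime to $q$ and to every $r\le R$.

We expand this function into a Fourier series on each compact fibre $|\xi|=u$. This gives $a^*(\fn)=\sum\chi(\fn)W_\chi(N\fn)$, the sum being over all Hecke characters. Give $K_\infty^\times$ the measure $d\gamma/|N\gamma|$, where $\cO$ has covolume $1$ for $d\gamma$. By the class number formula the fibres then have volume $\kappa$ relative to $du/u$. Unfolding, we find for every test function $k$ that
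\begin{equation}\label{unfold}
\kappa\int W_\chi(u)k(u)\,du=s(\chi)\int\Phi(\gamma)\chi_\infty(\gamma)k\Bigl(\frac{|N\gamma|}{N\fd}\Bigr)\,\iota\,dx\,dy\,dn,
\end{equation}
where $s(\chi)$ is the mean value of $\chi\one_\Gamma\sum_{r\le R}c_r(\ell)$ on $\mathcal G$.

Let $\pi_\Gamma$ be the measure of $\Gamma$ in $\mathcal G$. Counting classes, we have
\begin{equation}\label{piG}
\iota q^2\pi_\Gamma=|\Omega|q^{-2}\prod_{p|q}E_p^{-1}.
\end{equation}
On one class of $\Gamma$, the mean of $\chi c_r(\ell)$ is a product of local means. Fix $p$ and let $p^m\|q^2$. Let $\xi$ run over the generators of $\fd\otimes\ZZ_p$ in the given class modulo $p^m$, and let $J_k$ be the mean of $p^k\chi_p(\xi)\one_{p^k|\ell(\xi)}$, with $J_{-1}=0$. The local mean for $p^k\|r$ is $J_k-J_{k-1}$. Let $k_0\ge0$ be least such that $\chi_p$ is trivial on the units congruent to $1$ modulo $p^{k_0}$. Since $\ell(\fd)=\ZZ$, the number $J_k$ is constant for $k\ge\max(k_0,m,1)$. There are two cases.

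If $k_0\le m$, then $\chi_p(\xi)$ is constant. Apart from this constant factor, $J_k=p^{\min(k,m)}$ when $p|q$, while $J_0=1$ and $J_1=1+\sigma_p$ when $p\nmid q$.

If $k_0>m$, then $J_k=0$ for $k<k_0$, as we see on multiplying $\xi$ by the units congruent to $1$ modulo $p^{k_0-1}$. Moreover, $|J_{k_0}|$ does not exceed its value for the trivial character.

In both cases $\sum_k|J_k-J_{k-1}|$ is at most $p^m$ if $p|q$, and at most $1+|\sigma_p|$ if $p\nmid q$. Therefore $s(\chi)\ll q^2\pi_\Gamma$, and $s(\chi)=0$ unless the conductor divides $q^2r$ for some $r\le R$. For the trivial character we have
\begin{align*}
s(1)&=\pi_\Gamma\sum_{r_1|q^2}\vp(r_1)\sum_{\substack{r_2\le R/r_1\\(r_2,q)=1}}\mu(r_2)^2\prod_{p|r_2}\sigma_p\\
&=\bigl(1+O(R^{-1/3})\bigr)q^2\pi_\Gamma\prod_{p\nmid q}(1+\sigma_p).
\end{align*}
Since $\Phi\ge0$, formula~\eqref{unfold} now shows that $W\ge0$ and $W_\chi\ll W$. The value of $\int W$ follows from~\eqref{piG}, \eqref{kS} and $\int\Phi\,dx\,dy\,dn=(1+O(1/R))\int w$.

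By~\eqref{unfold}, $W_\chi(u)$ is $s(\chi)/\kappa\lc1$ times the integral of $\Phi\chi_\infty$ over the surface $|N\gamma|=uN\fd$ with its invariant measure. The support has measure $\lc1$, and $\Phi\le R^{3/2}/X$. In logarithmic coordinates each differentiation of $\Phi$ costs a factor $Q^{O(1)}X/H\le R^2$. As $\chi_\infty$ is trivial on positive scalars, this gives the derivative bounds in~\eqref{W}. If an archimedean parameter of $\chi$ has size $t>R^4$, partial integration gains any power of $R^2/t\le t^{-1/2}$. By Lemma A4 these characters can be moved to the error term in~\eqref{expand}. We let $\cX$ consist of the remaining characters with $s(\chi)\ne0$.

If $\Omega$ is homogeneous, then $\Psi$ is invariant under $\hat\ZZ^\times$, so $s(\chi)=0$ unless $\chi$ is trivial on $\hat\ZZ^\times$. The restriction of $\chi_d\circ N$ to this group is $\chi_d^3=\chi_d$, which is not trivial.

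\section{\bf Two estimations for the sieve}

We now choose $b_n=\sum_{N\fn=n}W(n)$ and verify the assumptions of Section 2 with
\[
X_\cA=\frac{|\Omega|}{q^2}\int w,\quad g(p)=\frac{\rho(p)}{p^2}\one_{p\nmid q},\qquad X_\cB=\kappa\int W,\quad g'(p)=1-E_p.
\]

\head{Lemma 6.1}{\sl The conditions~\eqref{H1}, \eqref{H2} and~\eqref{H3} hold.}

\head{Proof} Condition~\eqref{H1} is clear from Subsection 2.1. For $u\ge z$, the formulas~\eqref{kS} and~\eqref{W} give $X_\cB V'(u)=(1+O(R^{-1/3}))X_\cA V(u)$. By Lemma A4,
\[
V'(u)^{-1}\ge\sum_{\sqrt u<N\fn<u}N\fn^{-1}\gg\kappa\log u,
\]
and~\eqref{H3} follows.

The estimation of $r_d$ is a familiar lattice point count; compare [D]. We may assume $(d,q)=1$, since otherwise $r_d=0$. For each root $t$ of $f(t,1)$ modulo $m$ let $\Lambda_{t,m}$ be the lattice $x\equiv ty\pmod m$. One checks prime by prime that
\[
\one_{d|f(v)}=\sum_{lm=d}\ \prod_{p|l}(1-\nu(p))\sum_{t}\one_{v\in l\Lambda_{t,m}}.
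\]
By Lemma A2 and partial summation, the sum of $w(v)$ over $v\in\Omega\cap l\Lambda_{t,m}$ equals $X_\cA/l^2m$ with an error $\lc1+X/l|v_0|$. Here $v_0$ is a shortest non-zero vector of $\Lambda_{t,m}$, so $|v_0|\ll\sqrt m$. A given $v_0$ belongs to $\lc1$ of these lattices, because $m$ divides $f(v_0)\ne0$. Hence
\[
\sum_{d\le D}|r_d|\lc D+X\sqrt D\ll X^{15/8}\qquad\text{for }D=X^{7/4}.
\]

By inclusion--exclusion, the condition $d|N\fn$ is a signed sum of $\lc1$ conditions $\fe|\fn$ with $N\fe\ge d$. Lemma A4 and~\eqref{W} give $r'_d\ll R^{O(1)}X^{5/4}d^{-3/4}$, and the sum of this over $d\le X^{7/4}$ is $O(X^{15/8})$. Since $X^2\lc\Xi$, we obtain~\eqref{H2}.

\head{Lemma 6.2}{\sl The condition~\eqref{H4} holds.}

\head{Proof} We first show that ideals whose norm is $z$-rough but not squarefree may be inserted or removed at will, even with a multiplicity $\lc1$. For $W$ and $a^*$ this is clear. These functions are $O(R^{O(1)}/X)$, and there are $\lc X^3R/z$ such ideals in their support.

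For $a$, an imprimitive $v$ with $f(v)$ $z$-rough has content at least $z$, and there are $O(X^2/z)$ such points. A primitive $v$ with $p^2|f(v)$ and $p\ge z$ lies in one of at most three lattices of index $p^2$. By Lemma A2 each of these contains $O(1+X^2/p^2)$ primitive points with $|v|\le2X$. The sum over $z\le p\le X^{3/2}R$ is again $O(X^2/z)$.

Thus, up to an acceptable error, the sum in~\eqref{H4} is
\[
\sum_\fm\sum_\fn\lambda_{N\fm}\bigl(a(\fm\fn)-W(N\fm\fn)\bigr),
\]
where $\fm,\fn$ have squarefree $z$-rough norms and $p(N\fn)>p(N\fm)$. By~\eqref{ranges}, either $N\fm$ throughout or $N\fn$ throughout lies in $[U_1,U_2]$. For positive integers $p,p'\le X^4$ we have
\[
\one_{p>p'}=\int_0^1e((p-p')t)\sum_{1\le j\le X^4}e(-jt)\,dt,
\]
which separates the variables at a cost $O(\log X)$. So Lemma 5.1 allows us to replace $a$ by $a^*$, with an error $\lc X^2R^{-1/800}$. This is $O(\Xi/Q)$ if $C_1$ is large. We then insert~\eqref{expand}, whose error term contributes $\lc X^2R^{-2}$. The character $\chi=1$ cancels $W$.

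Write $\fn=\fn'\fp$, where $\fp$ is the prime factor of largest norm, and put $l=N\fm\fn'$. For given $\fm$ and $\fn'$, the ideal $\fp$ runs over all primes of degree one with $N\fp>t$, for some $t\ge z$. We may assume $t\le X^3R/l$. It remains to estimate
\begin{equation}\label{inner}
\sum_{\chi\in\cX,\ \chi\ne1}\Bigl|\sum_{N\fp>t}\chi(\fp)W_\chi(lN\fp)\Bigr|.
\end{equation}
We replace the condition $u=N\fp>t$ by a smooth function $k(u)$ which rises from $0$ to $1$ on $[t,t+tT^{-1/2}]$. As $|\cX|\le R^{O(1)}$, this changes~\eqref{inner} by $O(R^{O(1)}X^2/l\sqrt T)$, which is $O(\Xi/lQ)$ if $C_2$ is large. By~\eqref{W}, the functions
\[
g_\chi(u)=\frac{l\log z}{\Xi\log u}\,W_\chi(lu)k(u)
\]
satisfy the hypotheses of Lemma 4.1 with $P=\max(t,X^3/Rl)$. Hence~\eqref{inner} is $O(\Xi\log T/l(\log z)^2)$. The sum of $1/l$ over $\fm,\fn'$ is $O(\tau^{-6})$, and $\log T\ll\tau^9\log X$. The total is $O(\tau\,\Xi/\log X)$, as required.

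\section{\bf Primes represented by the form}

Apply Lemma 4.1 to the trivial character, with $g_1(u)=W(u)\log X/\Xi\log u$ and $P=X^3/R$. By~\eqref{W} this gives $\sum_pb_p=(1+O(\tau))\Xi/3\log X$. Proposition 2.1 and Lemmas 6.1 and 6.2 now yield the following.

\head{Lemma 7.1}{\sl Under the assumptions of Subsection 2.1 we have}
\[
\sum_{v\in\Omega,\ |f(v)|\ \rm prime}w(v)=\bigl(1+O(\tau)\bigr)\frac{\fS\int w}{3\log X}.
\]

It remains to remove the smoothing and the divisibility condition in~\eqref{data}. In the statements below $Q$ is a free parameter.

\head{Theorem 7.2}{\sl For every $\ve>0$ there is a number $L(\ve)$ with the following property. Let $Q\ge2$ and $X\ge Q^{L(\ve)}$. Let $f$ be an admissible binary cubic form whose coefficients are at most $Q$ in absolute value. Let $q\le Q$, and let $\Omega$ be a non-empty set of classes $v\pmod q$ with $(f(v),q)=1$. Let $\Box\subset[-X,X]^2$ be a square of side at least $X/Q$ and of area $|\Box|$. Then}
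\[
\Bigl|\#\{v\in\Box\cap\Omega;\ |f(v)|\ {\rm prime}\}-\frac{\fS\,|\Box|}{3\log X}\Bigr|\le\ve\,\frac{\fS\,|\Box|}{3\log X},
\]
{\sl where $\fS>0$ is given by~\eqref{sing}.}

\head{Proof} Take $\tau$ small in terms of $\ve$, and a large absolute constant $C$. If $L(\ve)$ is large, then $X$ is large in terms of $\tau$ and $Q^C\le X^{\tau^9}$. Increasing $Q$, we may assume that $Q^C=X^{\tau^9}$.

Replace $q$ by $q'=2f_0^2|\Delta|q$, and $\Omega$ by the set of its lifts modulo $q'$ on which $f$ is prime to $q'$. The new set is non-empty because $f$ has no fixed prime divisor, and it is homogeneous if $\Omega$ is. The value of $\fS$ does not change. We lose only the $O(X\log q')$ points at which $|f(v)|$ is a prime factor of $q'$. By~\eqref{kS}, the main term is at least $X^2Q^{-c}$ for an absolute constant $c\ge2$.

Choose a smooth $w$ with $0\le w\le\one_\Box$ which vanishes where $|f|\le X^3Q^{-3c-3}$. We take it equal to $1$ on $\Box$, except within $XQ^{-c-1}$ of the boundary and where $|f|\le2X^3Q^{-3c-3}$. We have $|f(x,y)|\ge\min|x-ty|^3$, the minimum being over the roots $t$ of $f(t,1)$. So the excepted set has area $O(X^2Q^{-c-1})$ and contains $O(X^2Q^{-c-1})$ lattice points. If $C$ is large, the assumptions of Subsection 2.1 hold with $Q^C$ in place of $Q$, and Lemma 7.1 gives the theorem.

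\head{Theorem 7.3}{\sl There is an absolute constant $L$ such that every admissible binary cubic form of discriminant $\Delta$ represents a prime $p\le|\Delta|^L$.}

\head{Proof} By Lemma A6 we may assume that the coefficients are bounded by some $Q$ with $2\le Q\ll|\Delta|^{1/2}$. Apply Theorem 7.2 with $\ve=\frac12$, $q=1$, $X=Q^{L(1/2)}$ and $\Box=[-X,X]^2$. It gives a prime $|f(v)|\le4QX^3$, which is represented by $f$ because $f(-v)=-f(v)$. The constants are absorbed into the exponent, since $|\Delta|\ge23$.

\head{Theorem 7.4}{\sl There is an absolute constant $L$ with the following property. Let $f$ be admissible with coefficients at most $Q$ in absolute value, where $Q\ge2$. Let $q\le Q$ and $(a,q)=1$, and suppose that $f(v)\equiv a\pmod q$ is soluble. Then, for every $N\ge Q^L$, the form $f$ represents a prime}
\[
p\equiv a\pmod q,\qquad N\le p\le N+N/Q.
\]

\head{Proof} Define the real number $x_0$ by $f(x_0,0)=N+N/2Q$ and put $X=2|x_0|$, so that $N/Q\le X^3\le16N$. On the square with centre $(x_0,0)$ and side $cX/Q^2$, the form varies by $O(cX^3/Q)$. For a small absolute $c$ its values there lie in $[N,N+N/Q]$. Apply Theorem 7.2 with $Q^2/c$ in place of $Q$, taking for $\Omega$ the set of solutions of the congruence.

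\head{Remarks} The statements about $x^3+2y^3$ in the Introduction are the cases $Q=q$, and $q=1$, $Q=N^{1/L}$, of Theorem 7.4, after an adjustment of $L$. The theorem of [O2] enters only through Lemma A5, for the characters $\chi_d\circ N$. By Lemma 5.2 these are absent when $\Omega$ is homogeneous. Hence Theorem 7.3, and Theorem 7.4 with $q=1$, use only classical facts about the zeros of $L$-functions.

\bigskip
\centerline{\bf Appendix}
\medskip

We state here the known results used above. The first is the fundamental lemma of the sieve; see [FI1, Theorem 6.9].

\head{Lemma A1} Let $\cA$ be a non-negative sequence whose congruence sums are $g(d)X_\cA+r_d$, with $g$ multiplicative and $0\le g(p)\le\min(3/p,7/8)$. For $s\ge40$ we have
\[
S(\cA,u)=X_\cA V(u)\bigl(1+O(e^{-s})\bigr)+O\Bigl(\sum|r_d|\Bigr),
\]
where $d\le u^s$ runs over the squarefree integers composed of primes less than $u$.

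\head{Lemma A2} Let $\Lambda$ be a lattice of rank at most three with successive minima $\lambda_i$. Then $\prod\lambda_i\asymp\det\Lambda$, and a ball of radius $t$ contains $O(\prod(1+t/\lambda_i))$ points of $\Lambda$. In rank two, a convex region of area $S$ and diameter $O(t)$ contains $S/\det\Lambda+O(1+t/\lambda_1)$ points of any coset of $\Lambda$, and $\Lambda$ has $O(1+t^2/\det\Lambda)$ primitive vectors of length at most $t$.

\head{Lemma A3} Let $(\beta_\vb)$ be supported on $|\vb|\le2B$. If every cube of side $1/B$ in $\RR^3/\ZZ^3$ contains at most $M$ of the points $\xi_j$, then the large sieve gives
\[
\sum_j|\hat\beta(\xi_j)|^2\ll MB^3\sum_\vb|\beta_\vb|^2.
\]
If $\sum|c_n|<\infty$ and $T\ge1$, then by [Ga, Theorem 1]
\[
\int_{-T}^T\Bigl|\sum c_nn^{-it}\Bigr|^2dt\ll T^2\int_0^\infty\Bigl|\sum_{y<n\le ye^{1/T}}c_n\Bigr|^2\frac{dy}y.
\]

\head{Lemma A4} Let $K$ be a cubic field and $T\ge|d_K|$. Then $\kappa^{\pm1}\le T^{O(1)}$, and there are at most $T^{O(1)}$ Hecke characters with $\|\chi\|\le T$. For these, $L(s,\chi)$ and $L'(s,\chi)$ are $O((T|s|)^{O(1)})$ in $\frac12\le\mathrm{Re}\,s\le2$, $|s-1|\ge\frac14$, and
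\[
\sum_{N\fn\le y}\chi(\fn)=\one_{\chi=1}\kappa y+O(T^{O(1)}y^{3/4})\qquad(y>0).
\]
The last estimate holds without main term for the product $\chi(\fn)\bar\chi'(\fn)$ formed from two distinct such characters.

\head{Proof} The class number $h$ and the regulator satisfy $1\ll h\,\mathrm{Reg}\ll|d_K|$, which bounds $\kappa$. Fix the restriction of $\chi$ to $\hat\cO^\times$ and the integers $k$ at the infinite places. The parameters $t$ then lie in a coset of the dual of the logarithmic unit lattice. The unit lattice has first minimum $\gg1$, so there are $O(T^2\mathrm{Reg})$ possibilities, and each belongs to at most $h$ characters. The rest is the convexity bound and Perron's formula; see [IK, Chapter 5].

\head{Lemma A5} There is an absolute $c>0$ such that, for $K$ cubic and $\|\chi\|\le T$, the function $G(s,\chi)$ of~\eqref{mellin} is holomorphic and $O(\log T)$ in the region $\mathrm{Re}\,s\ge1-c/\log T$, $|\mathrm{Im}\,s|\le T$.

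\head{Proof} By the classical argument of de la Vall\'ee Poussin [IK, Sections 5.4 and 5.10], a region of this shape and twice the height contains no zero of $L(s,\chi)$, except possibly one real zero $\beta$ when $\chi^2=1$. Such a $\beta$ is a zero of $\zeta_F$, where $F$ is the extension of $K$ of degree at most two attached to $\chi$, and $|d_F|\le T^3$.

Stark [St, Lemma 8] proved that, for a field $F$ of degree $n$, a real zero of $\zeta_F$ in $[1-(4\,n!\log|d_F|)^{-1},1)$ is a zero of the zeta function of a quadratic subfield. As $K$ has no such subfield, for small $c$ we must have $F=K(\sqrt d)$, $\chi=\chi_d\circ N$ and $L(\beta,\chi_d)=0$, with $|d|\le T$. This is excluded by the theorem of [O2], reproved in [K]: every real zero $\beta\in(0,1)$ of $L(s,\chi_d)$ satisfies $(1-\beta)\log|d|\gg1$. The bound for $G$ follows from the zero-free region as in [MV, Theorem 11.4].

\head{Lemma A6} Every irreducible integral binary cubic form of discriminant $\Delta$ is equivalent under $GL_2(\ZZ)$ to one with coefficients $O(|\Delta|^{1/2})$. This is classical reduction theory; see [EG, Chapter 13].

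\begin{thebibliography}{MMT}
\bibitem[AO]{AO} L.M. Adleman and A.M. Odlyzko, Irreducibility testing and factorization of polynomials, Math. Comp. 41 (1983), 699--709.
\bibitem[CW]{CW} X. Chang and H. Wang, An exhaustion-aware product moment and zero-free half-planes for Hecke $L$-functions, arXiv:2611.00924.
\bibitem[D]{D} S. Daniel, On the divisor-sum problem for binary forms, J. reine angew. Math. 507 (1999), 107--129.
\bibitem[EG]{EG} J.-H. Evertse and K. Gy\H{o}ry, Discriminant Equations in Diophantine Number Theory, Cambridge Univ. Press, 2017.
\bibitem[Fo]{Fo} E. Fogels, On the distribution of prime ideals, Acta Arith. 7 (1962), 255--269.
\bibitem[FI1]{FI1} J.B. Friedlander and H. Iwaniec, Opera de Cribro, Amer. Math. Soc., 2010.
\bibitem[FI2]{FI2} J.B. Friedlander and H. Iwaniec, Sifting for small primes from an arithmetic progression, Sci. China Math. 66 (2023).
\bibitem[Ga]{Ga} P.X. Gallagher, A large sieve density estimate near $\sigma=1$, Invent. Math. 11 (1970), 329--339.
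\bibitem[Gr]{Gr} S. Graham, On Linnik's constant, Acta Arith. 39 (1981), 163--179.
\bibitem[GHS]{GHS} A. Granville, A.J. Harper and K. Soundararajan, A new proof of Hal\'asz's theorem, and its consequences, Compos. Math. 155 (2019), 126--163.
\bibitem[G]{G} B. Green, Roth's theorem in the primes, Ann. of Math. 161 (2005), 1609--1636.
\bibitem[GT]{GT} B. Green and T. Tao, Linear equations in primes, Ann. of Math. 171 (2010), 1753--1850.
\bibitem[Ha]{Ha} G. Harman, Prime-Detecting Sieves, Princeton Univ. Press, 2007.
\bibitem[HB]{HB} D.R. Heath-Brown, Primes represented by $x^3+2y^3$, Acta Math. 186 (2001), 1--84.
\bibitem[HM1]{HM1} D.R. Heath-Brown and B.Z. Moroz, Primes represented by binary cubic forms, Proc. London Math. Soc. 84 (2002), 257--288.
\bibitem[HM2]{HM2} D.R. Heath-Brown and B.Z. Moroz, On the representation of primes by cubic polynomials in two variables, Proc. London Math. Soc. 88 (2004), 289--312.
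\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.
\bibitem[K]{K} B. Kerr, A simpler proof that there are no Landau--Siegel zeros, arXiv:2610.21099.
\bibitem[Li]{Li} X. Li, Prime values of a sparse polynomial sequence, arXiv:2111.05403.
\bibitem[L]{L} Yu.V. Linnik, On the least prime in an arithmetic progression I, II, Mat. Sbornik 15 (1944), 139--178, 347--368.
\bibitem[Liu]{Liu} B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835.
\bibitem[MMT]{MMT} K. Matom\"aki, J. Merikoski and J. Ter\"av\"ainen, Primes in arithmetic progressions and short intervals without $L$-functions, arXiv:2401.17570.
\bibitem[Ma]{Ma} J. Maynard, Primes represented by incomplete norm forms, Forum Math. Pi 8 (2020), e3.
\bibitem[Me]{Me} J. Merikoski, On Gaussian primes in sparse sets, arXiv:2302.11331.
\bibitem[MV]{MV} H.L. Montgomery and R.C. Vaughan, Multiplicative Number Theory I, Cambridge Univ. Press, 2007.
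\bibitem[O1]{O1} OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, September 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, Uniform exclusion of Landau--Siegel zeros, preprint, October 2026, github.com/openai/math.
\bibitem[SS]{SS} A.N. Skorobogatov and E. Sofos, Schinzel Hypothesis on average and rational points, Invent. Math. 231 (2023), 673--739.
\bibitem[St]{St} H.M. Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. 23 (1974), 135--152.
\bibitem[TZ]{TZ} J. Thorner and A. Zaman, An explicit bound for the least prime ideal in the Chebotarev density theorem, Algebra Number Theory 11 (2017), 1135--1197.
\bibitem[W]{W} A. Weiss, The least prime ideal, J. reine angew. Math. 338 (1983), 56--94.
\end{thebibliography}

\end{document}
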